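\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\title{Stochastic homogenization and rough boundaries:\\ relative estimates for the Green function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
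We study the Dirichlet problem for scalar elliptic equations with random or periodic coefficients, in domains whose boundary may be singular at every point and on every scale. We work in any dimension and in any inner uniform domain that satisfies Hardy's inequality, such as a Lipschitz domain, a slit polygon or a snowflake. We prove that the ratio of the heterogeneous Green function to the homogenized one is bounded above and below down to microscopic distance from the boundary, and that it tends to $1$ at an explicit rate. The 2-scale expansions of its first and mixed derivatives hold with the same relative accuracy. In Lipschitz domains the relative error has the optimal order $\eps/\mathrm{distance}$, for periodic media and for standard Gaussian media in dimension $d\ge3$. We deduce a large-scale boundary regularity estimate with the exact singular weight, the comparability of harmonic measures, and an expansion that stays valid up to the singular boundary.
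\end{abstract}

\section{Introduction}

Fields concentrate at notches, edges and cracks, and these are the places where the usual error estimates of homogenization say least. Josien, Raithel and Sch\"affner \cite{JRS} asked for a method that gives fine estimates in non-smooth domains, and developed one for planar sectors. They corrected each singular function $r^{n\pi/\omega}\sin(n\pi\vartheta/\omega)$ of the Laplacian, and derived from these corner correctors a regularity theory and a pointwise error estimate.

That approach needs a list of singular functions. A general Lipschitz domain has no such list, and neither has a rough crack. We show that none is needed. For a large class of domains, the heterogeneous operator reproduces the boundary behavior of the homogenized one with a small \emph{relative} error, whatever that behavior may be.

\subsection{The problem}

Let $\Omega\subset\R^d$, $d\ge2$, be a domain and put $\delta=\dist(\cdot,\partial\Omega)$. We compare the solutions of
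\begin{equation}\label{eq:pb}
-\nabla\cdot a(\tfrac\cdot\eps)\nabla u_\eps=f=-\nabla\cdot\bar a\nabla\bar u\quad\text{in }\Omega,\qquad u_\eps=\bar u=0\quad\text{on }\partial\Omega,
\end{equation}
through the Green functions $G_\eps$ and $\bar G$. Near a rough boundary, $\bar G$ vanishes at a rate that changes from point to point and from scale to scale. An absolute error bound is of little use there, since it may be far larger than $\bar G$. The simplest case of our main theorem is the following. If $a$ is symmetric, measurable and periodic, and $\Omega$ is any bounded Lipschitz domain, then
\begin{equation}\label{eq:headline}
|G_\eps(x,y)-\bar G(x,y)|\le\frac{C\eps}{\min\{\delta(x),\delta(y),|x-y|\}}\,\bar G(x,y),\qquad G_\eps(x,y)\ge\frac1C\,\bar G(x,y),
\end{equation}
whenever the minimum is at least $\eps$. For random media we bound all moments. In rougher domains the exponent $1$ is replaced by an exponent $\kappa$ that is read off from $\bar G$.

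\subsection{Earlier work on microstructure and non-smooth geometry}

In smooth domains, the pointwise theory for periodic media is due to Avellaneda and Lin \cite{AL} and to Kenig, Lin and Shen \cite{KLS14}. The latter prove $|G_\eps-\bar G|\le C\eps|x-y|^{1-d}$ in $C^{1,1}$ domains, and expand the derivatives by means of Dirichlet correctors. For random media we refer to \cite{AKM,BGO,GNO,GNO2}. Pointwise results near singular boundary points are available for sectors \cite{JRS}, and Bella, Fischer, Josien and Raithel \cite{BFJR} recently proved that gradients decay at the edges of a convex polytope.

In general Lipschitz domains the known error estimates are integral ones \cite{KLS12,WX}. For periodic media, Kenig and Shen \cite{KS} proved uniform nontangential maximal estimates. Shen and Zhuge \cite{SZ} extended these to measurable coefficients, by way of a reverse H\"older inequality for the large-scale harmonic measure; see also \cite{DGMQ}. These results place the heterogeneous harmonic measure in a good class of weights. Corollary \ref{cor} shows that it is comparable to the homogenized one, ball by ball.

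Two older lines of work are close to ours in spirit. Ancona \cite{An97} proved that two Green functions are comparable if the coefficients approach each other at a Dini rate near the boundary. In our setting $a-\bar a$ is of order one everywhere. Killed random walks were compared with Brownian motion by Varopoulos \cite{Va} in Lipschitz domains, using gradient bounds for the Green function, and by Denisov and Wachtel \cite{DW} in cones.

\subsection{General discussion of the method}

We never construct an approximate solution that satisfies the boundary condition. We write $G_\eps-\bar G$ in terms of the homogenization commutator $(a-\bar a)\nabla u$ of \cite{AKM,DGO} and split the result over Whitney balls. Each piece is then an interior problem. This gives an integral inequality for $G_\eps$, whose kernel is not small in the boundary layer.

To solve this inequality we use the negative curvature of the quasihyperbolic metric \cite{BHK}. By a theorem of Ancona \cite{An87}, both Green functions are almost multiplicative along geodesics. The integral inequality thus becomes a one-dimensional Gronwall inequality along the geodesic from $y$ to $x$. A crude estimate of its coefficients shows that $G_\eps$ and $\bar G$ are comparable. Inserting this back into the coefficients gives the sharp rate.

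\subsection{Summary}

Section \ref{sec:main} states the results and Section \ref{sec:strategy} the intermediate steps. These steps are proved in Sections \ref{sec:pot}--\ref{sec:int}. The main results follow in Sections \ref{sec:ann} and \ref{sec:bdry}, and the lower bound in Section \ref{sec:low}. The appendix proves Ancona's inequality in the form that we use.

\section{Main results}\label{sec:main}

After a linear change of variables, $\bar a=\Id$. Except in Theorem \ref{th:bdry} we set the microscopic scale to $1$ and work in a domain $D\subsetneq\R^d$, bounded or not, which stands for $\eps^{-1}\Omega$. We write $\delta=\dist(\cdot,\partial D)$. The Dirichlet Green functions of $-\nabla\cdot a\nabla$ and $-\Delta$ in $D$ are $G$ and $\bar G$, and $Gf=\int G(\cdot,y)f(y)\dd y$. With $\langle\cdot\rangle$ the expectation and $B$ a ball, we set
\[
\|X\|_p=\langle|X|^p\rangle^{1/p},\qquad [u]_B=\Big(\fint_B|u|^2\Big)^{1/2},\qquad \osc_Bu=\Big[u-\fint_Bu\Big]_B .
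\]
Throughout, $p\in[2,\infty)$ is arbitrary and repeated coordinate indices are summed. The constants in $\lesssim$ and $\approx$ are deterministic. They depend only on $d$, $p$ and the constants in the assumptions in force.

\subsection{The geometry and the homogenized problem}\label{sec:geo}

Let $d_D(x,y)$ be the infimum of the lengths of the curves in $D$ from $x$ to $y$. We use three conditions, all invariant under dilation.
\begin{enumerate}[label=\textbf{D.\arabic*}]
\item\label{D1} (Hardy's inequality) $\int_D u^2\delta^{-2}\le H\int_D|\nabla u|^2$ for all $u\in C_c^\infty(D)$.
\item\label{D2} (Inner uniformity) Any $x,y\in D$ are joined in $D$ by a curve of length at most $A\,d_D(x,y)$, each point $z$ of which cuts it into two arcs, the shorter having length at most $A\,\delta(z)$.
\item\label{D3} (Energy in boundary layers) There are $\kappa\in(0,1]$ and $C_\kappa$ such that
\[
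\delta(w)^{d-2}\int_{\{\delta<t\delta(w)\}}\frac{\bar G(w,z)^2}{\delta(z)^2}\dd z\le C_\kappa t^\kappa\qquad\text{for all }w\in D,\ 0<t\le\tfrac12 .
\]
\end{enumerate}
Condition \ref{D1} holds under the capacity density condition, and with $H=16$ in every simply connected planar domain \cite{An86}. Conditions \ref{D1} and \ref{D2} both hold in Lipschitz domains, in nontangentially accessible (NTA) domains, in polygons with slits and in simply connected planar John domains. Condition \ref{D3} is no further restriction and only serves to name an exponent.

\begin{lemma}\label{lem:kappa}
Condition \ref{D1} implies \ref{D3} for some $\kappa>0$. If $D$ is a bounded Lipschitz domain, or the region above a Lipschitz graph, then \ref{D3} holds with $\kappa=1$.
\end{lemma}

The quasihyperbolic distance $k(x,y)$ is the infimum of $\int\dd s/\delta$ over the curves in $D$ from $x$ to $y$. It satisfies $|\ln(\delta(x)/\delta(y))|\le k(x,y)$, and it is attained on a geodesic $\Gamma(x,y)$. We call $D$ \emph{hyperbolic} if, for some $h_0\ge1$, each side of any geodesic triangle lies within $k$-distance $h_0$ of the union of the other two. We use the following result \cite[Th.~2.10 \& Th.~3.6]{BHK}: \emph{under \ref{D2}, $D$ is hyperbolic, and every geodesic has the two properties in \ref{D2} with a constant $A'$. Both $h_0$ and $A'$ depend only on $A$.}

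\subsection{Assumptions on the medium}

The first three assumptions are essentially those of \cite{JRS}, in averaged form and in any dimension. Stationarity is not required.
\begin{enumerate}[label=\textbf{A.\arabic*}]
\item\label{A1} The field $a$ is measurable and symmetric, and $\lambda\Id\le a\le\lambda^{-1}\Id$ on $\R^d$.
\item\label{A2} There are correctors $\phi_i\in H^1_{\rm loc}$ and skew-symmetric matrix fields $\sigma_i\in L^2_{\rm loc}$ with
$(a-\Id)e_i=-a\nabla\phi_i+\nabla\cdot\sigma_i$, where $(\nabla\cdot\sigma_i)_j=\partial_l\sigma_{ijl}$.
\item\label{A3} There are $\nu\in(0,1]$ and $\tilde\nu\ge0$ with $\|\osc_{B_r(x)}(\phi,\sigma)\|_p\le c_p\,r^{1-\nu}\ln^{\tilde\nu}(r+2)$ for all $x$, $r\ge1$ and $p$.
\end{enumerate}
The fourth assumption is optional. It only removes a logarithm.
\begin{enumerate}[label=\textbf{A.\arabic*},start=4]
\item\label{A4} We have $\nu=1$ and $\tilde\nu=0$. There are $\psi_{ij}\in H^1_{\rm loc}$, skew-symmetric $\Psi_{ij}\in L^2_{\rm loc}$, constant vectors $b_{ij}$ with $\xi_i\xi_j\,\xi\cdot b_{ij}=0$ for all $\xi\in\R^d$, and $\nu'>0$, such that for all $x$, $r\ge1$ and $p$
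\[
(a\phi_i-\sigma_i)e_j=b_{ij}-a\nabla\psi_{ij}+\nabla\cdot\Psi_{ij},\qquad \|\osc_{B_r(x)}(\psi,\Psi)\|_p\le c_p\,r^{1-\nu'} .
\]
\end{enumerate}
Stationary media with finite range of dependence satisfy \ref{A3} with $\nu=1$, and with $\tilde\nu=\frac12$ if $d=2$ and $\tilde\nu=0$ if $d\ge3$ \cite{AKM}. Slowly decaying correlations lead to $\nu<1$ \cite{GNO2}. Assumption \ref{A4} is classical for symmetric periodic media. For $d\ge3$ it also holds for the symmetric Gaussian media with integrable correlations of \cite{DO}; see Def.~2.1, Prop.~2.2 and Lem.~2.4 there.

Our rate is the slower of the rate of the medium and the rate of the geometry:
\begin{equation}\label{eq:R}
\cR(m)=\begin{cases}m^{-\kappa}&\text{if $\kappa<\nu$ or if \ref{A4} holds},\\ m^{-\nu}\ln^{\tilde\nu}(m+2)&\text{if }\kappa>\nu,\\ m^{-\nu}\ln^{\tilde\nu+1}(m+2)&\text{otherwise.}\end{cases}
\end{equation}

\subsection{Statement of the results}

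Assumptions \ref{A1}--\ref{A3} are in force from now on. For $x,y\in D$ we put
\[
m_x=\min\{\delta(x),|x-y|\},\qquad m_y=\min\{\delta(y),|x-y|\},\qquad m=\min\{m_x,m_y\}.
\]

\subsubsection{Relative homogenization of the Green function}

\begin{theorem}\label{th:main}
Assume \ref{D1}--\ref{D3}. If $m\ge1$, then
\begin{equation}\label{eq:main}
\Big\|\frac{G(x,y)}{\bar G(x,y)}\Big\|_p+\Big\|\frac{\bar G(x,y)}{G(x,y)}\Big\|_p\lesssim1,\qquad\Big\|\frac{G(x,y)}{\bar G(x,y)}-1\Big\|_p\lesssim\cR(m).
\end{equation}
If $m\ge8$, then, with $E_i=e_i+\nabla\phi_i$,
\begin{align}
\big\|[\nabla G(\cdot,y)-\partial_{x_i}\bar G(x,y)E_i]_{B_1(x)}\big\|_p&\lesssim\cR(m)\,\frac{\bar G(x,y)}{m_x},\label{eq:grad}\\
\big\|[\nabla_x\nabla_yG-\partial_{x_i}\partial_{y_j}\bar G(x,y)\,E_i\otimes E_j]_{B_1(x)\times B_1(y)}\big\|_p&\lesssim\cR(m)\,\frac{\bar G(x,y)}{m_xm_y}.\label{eq:mixed}
\end{align}
\end{theorem}

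With Lemma \ref{lem:kappa}, this contains \eqref{eq:headline}. Parts (i) and (iii) of the next result extend the leading-order regularity estimate and the first corner corrector of \cite{JRS} to rough domains.

\begin{corollary}\label{cor}
Assume \ref{D1}--\ref{D3}.
\begin{enumerate}[label=(\roman*)]
\item \emph{(Large-scale regularity)} Let $x\ne w$ and $R=\delta(w)$ satisfy $4\le\delta(x)\le R$ and $d_D(x,w)\lesssim R$. There is a random variable $C_*$ with $\|C_*\|_p\lesssim1$ such that every $a$-harmonic function $u$ in $D\cap B_{4R}(x)$ that vanishes on $\partial D\cap B_{4R}(x)$ satisfies
\[
[\nabla u]_{B_1(x)}\le C_*\,\frac{R^{d-2}\bar G(x,w)}{\delta(x)}\Big(R^{-d}\int_{D\cap B_{4R}(x)}u^2\Big)^{1/2}.
\]
\item \emph{(Harmonic measure)} Let $D$ be a bounded NTA domain, and let $\omega^y$, $\bar\omega^y$ be the harmonic measures of the two operators. There is $C$, depending on the NTA constants, such that $\omega^y(B_r(\xi))/\bar\omega^y(B_r(\xi))$ and its inverse have $\|\cdot\|_p\lesssim1$ whenever $\xi\in\partial D$, $C\le r\le\diam D/C$, $y\notin B_{2r}(\xi)$ and $\delta(y)\ge1$.
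\item \emph{(Geometric corrector)} Let $D$ be unbounded, and let $\bar\tau>0$ be harmonic in $D$ and vanish on $\partial D$. There is an $a$-harmonic function $\tau>0$ vanishing on $\partial D$ such that $\|\tau(x)-\bar\tau(x)\|_p\lesssim\cR(\delta(x))\,\bar\tau(x)$ whenever $\delta(x)\ge1$.
\end{enumerate}
\end{corollary}

\subsubsection{Expansion up to the singular boundary}

Below the microscopic scale, $G$ and $\bar G$ need not be comparable. A single function accounts for the discrepancy. Let $\Omega$ have diameter $1$ and satisfy \ref{D1}--\ref{D3}. Let $f,f_0\in C_c^\infty(\Omega)$ with $0\le f_0\not\equiv0$, and let $\delta_0$ be the distance from their supports to $\partial\Omega$. Let $u_\eps,\bar u$ solve \eqref{eq:pb}, and let $\tau_\eps,\bar\tau$ solve it with $f_0$ in place of $f$. We call $\gamma=\bar u/\bar\tau$ the \emph{intensity}. By the boundary Harnack principle for the Laplacian \cite{ALM}, it is H\"older continuous for $d_\Omega$.

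\begin{theorem}\label{th:bdry}
Let $\beta\in(0,1]$ be such that $|\gamma(x)-\gamma(x')|\lesssim d_\Omega(x,x')^\beta$. For $\eps\le\delta_0/8$ and every $x\in\Omega$ with $\delta(x)\le\delta_0/2$,
\begin{equation}\label{eq:bdry}
\Big\|\frac{u_\eps(x)}{\tau_\eps(x)}-\gamma(x)\Big\|_p\lesssim\cS(x):=\int_{\max\{\delta(x),\eps\}}^1s^{\beta}\,\cR\Big(\frac s\eps\Big)\frac{\dd s}s .
\end{equation}
If $\delta(x)\le\eps$, the same bound holds for $\frac{\delta(x)}{\tau_\eps(x)}[\nabla u_\eps-\gamma(x)\nabla\tau_\eps]_{B_{\delta(x)/4}(x)}$. The constants may also depend on $\Omega$, $f$, $f_0$ and $\beta$.
\end{theorem}

At any singular point, the microscopic field is therefore the homogenized intensity times a field that does not depend on $f$. In a Lipschitz domain, under \ref{A4} and for $\beta<1$, the error is $\cS(x)\lesssim\eps(\delta(x)+\eps)^{\beta-1}$.

\subsubsection{Domains with cusps and bottlenecks}

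\begin{theorem}\label{th:hyp}
Let $D$ be hyperbolic and satisfy \ref{D1}. There is $\alpha=\alpha(\lambda,H,\nu)>0$ such that, for $m\ge1$,
\[
\Big\|\ln\frac{G(x,y)}{\bar G(x,y)}\Big\|_p\lesssim m^{-\alpha}+\int_{\Gamma(x,y)}\min\{1,\delta^{-\alpha}\}\frac{\dd s}\delta .
\]
\end{theorem}

In a simply connected planar domain, Koebe's theorem makes $k$ equivalent to the Poincar\'e metric. Theorem \ref{th:hyp} thus holds in \emph{every} such domain, with constants that do not depend on the domain.

\subsection{An explicit illustration}\label{sec:ex}

Let $\Phi_i(x)=x_i+\frac18\sin(2\pi x_i)$ and $a=\det(\nabla\Phi)(\nabla\Phi)^{-2}$. This field is smooth and periodic. Each $a\nabla\Phi_i$ is divergence-free with mean $e_i$, so $\bar a=\Id$. For this medium, the quantity in \ref{D3} is also a lower bound for the error.

\begin{proposition}\label{prop:low}
Let $S\subset\Z^d$ be such that $D=\R^d\setminus(S+[-\frac34,\frac34]^d)$ is connected and satisfies \ref{D1}. If $x,y\in\Z^d\cap D$ and $\delta(x)/4\le|x-y|\le\delta(x)/2$, then
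\[
\frac{G(x,y)}{\bar G(x,y)}-1\gtrsim\delta(x)^{d-2}\int_{\{\delta<1/100\}}\frac{\bar G(x,z)^2}{\delta(z)^2}\dd z .
\]
\end{proposition}

In these domains a rate $m^{-\kappa}$ thus forces the inequality in \ref{D3} for the microscopic layer. In a half-space the right-hand side is of order $1/m$, so \eqref{eq:headline} is optimal.

The same medium shows that \ref{D2} cannot be dropped from Theorem \ref{th:main}. By a change of variables, $G(x,y)$ is the Green function of $-\Delta$ in $\Phi(D)$, evaluated at $(\Phi(x),\Phi(y))$. The map $\Phi$ fixes $\Z^d$ and widens the strip $\R\times(\frac34,2n-\frac34)$ by $\frac14$. In a strip of width $W$, the Green function decays like $e^{-\pi|x-y|/W}$. Hence $\ln(G/\bar G)\approx|x-y|/n^2$ for distant lattice points on the axis. This is the integral in Theorem \ref{th:hyp} with $\alpha=1$.

\subsection{Discussion}

The proof uses positivity, so it does not cover systems. We treat only Dirichlet conditions. In a sector, \cite{JRS} reaches the rate $\eps^\nu$, up to logarithms, at microscopic distance from the tip by using several corner correctors. Theorem \ref{th:bdry} uses one, and its rate there is limited by $\beta$. We do not claim that the power of the logarithm in the last case of \eqref{eq:R} is optimal.

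In \cite{JRS} the full rate requires $2\pi/\omega\ge\nu$, and it is asked whether a restriction of this kind is merely technical. A ball of radius $t$ around the tip carries the energy $t^{2\pi/\omega}$, so its counterpart here is $\kappa\ge\nu$. Proposition \ref{prop:low} shows that, in our setting, concentration of energy at the boundary does slow down homogenization.

\section{Strategy of proof}\label{sec:strategy}

\subsection{A local commutator estimate}

We measure the quality of homogenization in a ball by
\[
\Theta(z,r)=\min\{1,\,r^{-1}\osc_{B_r(z)}(\phi,\sigma)\},\qquad\theta(z,r)=\min\{\Theta(z,r),\,r^{-2}\osc_{B_r(z)}(\psi,\Psi)\},
\]
with $\theta=\Theta$ if \ref{A4} is not assumed. Passing to a smaller ball of comparable radius increases these quantities by at most a constant factor. We abbreviate $\Theta(z)=\Theta(z,\delta(z))$ and $\theta(z)=\theta(z,\delta(z))$. For $r\ge1$ we have $\|\theta(z,r)\|_p\lesssim\eta(r)$, where $\eta(r)=r^{-1-\nu'}$ under \ref{A4} and $\eta(r)=r^{-\nu}\ln^{\tilde\nu}(r+2)$ otherwise. The rate \eqref{eq:R} is chosen so that, for $r,t\gtrsim1$,
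\begin{equation}\label{eq:Rprop}
r^{-\kappa}+r^{-\nu}\ln^{\tilde\nu}(r+2)+\sum_{1\le2^j\le2r}\eta(2^j)\Big(\frac{2^j}r\Big)^\kappa\lesssim\cR(r),\qquad\cR(tr)\lesssim t^{-c}\,\cR(r).
\end{equation}

\begin{lemma}\label{lem:comm}
Let $B=B_r(z)$, and let $u\in H^1(B)$ solve $-\nabla\cdot a\nabla u=f\in L^2(B)$. Let $\zeta\in C_c^\infty(B)$ satisfy $|\nabla^l\zeta|\le r^{1-l}$ for $l=1,2,3$. Then
\[
\Big|\fint_B\nabla\zeta\cdot(a-\Id)\nabla u\Big|\lesssim\Theta(z,r)\big([\nabla u]_B+r[f]_B\big).
\]
If $f=0$, one may replace $\Theta$ by $\theta$.
\end{lemma}

\begin{proof}
The bound with $1$ in place of $\Theta$ is clear. By \ref{A2},
\[
(a-\Id)\nabla\zeta=-a\nabla(\phi_i\partial_i\zeta)+\nabla\cdot(\sigma_i\partial_i\zeta)+(a\phi_i-\sigma_i)\nabla\partial_i\zeta .
\]
The middle term is compactly supported and, by skew-symmetry, divergence-free. As $a$ is symmetric, we get
\[
\int\nabla\zeta\cdot(a-\Id)\nabla u=-\int f\phi_i\partial_i\zeta+\int\nabla u\cdot(a\phi_i-\sigma_i)\nabla\partial_i\zeta .
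\]
This remains true if we subtract from $\phi,\sigma$ their averages on $B$, which proves the first claim. Under \ref{A4} we have in the same way
\[
(a\phi_i-\sigma_i)\nabla\partial_i\zeta=b_{ij}\partial_{ij}\zeta-a\nabla(\psi_{ij}\partial_{ij}\zeta)+\nabla\cdot(\Psi_{ij}\partial_{ij}\zeta)+(a\psi_{ij}-\Psi_{ij})\nabla\partial_{ij}\zeta,
\]
and we may subtract from $\psi,\Psi$ their averages. The field $b_{ij}\partial_{ij}\zeta$ is divergence-free. So, if $f=0$, only the last term contributes when we test with $\nabla u$.
\end{proof}

The gain from $\Theta$ to $\theta$ is the weak-norm improvement for symmetric media used in \cite{BFFO}.

\subsection{The averaged Green function}

Fix a radial $\varrho\in C_c^\infty(B_1)$ with $\varrho\ge0$, $\int\varrho=1$ and $\varrho>0$ on $\overline{B_{1/2}}$. Put $\varrho_{y,r}=r^{-d}\varrho((\cdot-y)/r)$ and $u^r(y)=\int\varrho_{y,r}u$. By Newton's theorem, for fixed $t\in(0,1)$,
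\begin{equation}\label{eq:newton}
\varrho_{y,tr}-\varrho_{y,r}=-\Delta\zeta\quad\text{with}\quad\zeta\in C_c^\infty(B_r(y)),\quad|\nabla^l\zeta|\lesssim_{t,l}r^{2-d-l}.
\end{equation}
We define
\[
f_y=\delta(y)^{\frac d2-1}\varrho_{y,\delta(y)/100},\qquad u_y=Gf_y,\qquad g(x,y)=\int f_xu_y,\qquad\dd\mu=\delta^{-d}\dd z,
\]
and $\bar u_y$, $\bar g$ in the same way from $\bar G$. The kernel $g$ is symmetric and dimensionless. The next two lemmas use only \ref{A1}, so they also apply to $\bar g$.

\begin{lemma}\label{lem:basic}
Assume \ref{D1}.
\begin{enumerate}[label=(\roman*)]
\item For $z,z'\in B_{\delta(y)/4}(y)$ we have $G(z,z')\approx|z-z'|^{2-d}$ if $d\ge3$, and $G(z,z')\approx\ln(\delta(y)/|z-z'|)$ if $d=2$.
\item $g(y,y)\approx1$, \ $g(z,y)\approx\delta(z)^{\frac d2-1}u_y(z)$, \ $g(z,y)\lesssim e^{Ck(z,z')}g(z',y)$, \ and $\delta^{2+l}|\nabla^lf_y|\lesssim_lu_y$.
\item $g(x,y)\lesssim(\delta(x)\delta(y))^{\frac d2-1}G(x,y)$, with $\approx$ if $20|x-y|\ge\max\{\delta(x),\delta(y)\}$.
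\item With $\alpha_0=\lambda/(2\sqrt H)$, we have $\int e^{2\alpha_0k(y,z)}g(y,z)^2\dd\mu(z)\lesssim1$.
\item $g(x,w)g(w,y)\lesssim g(x,y)$ for all $x,w,y\in D$.
\end{enumerate}
\end{lemma}

By (iii) and (iv), condition \ref{D3} implies
\begin{equation}\label{eq:layer}
\int_{\{\delta<s\}}\bar g(w,\cdot)^2\dd\mu\lesssim\Big(\frac s{\delta(w)}\Big)^\kappa\qquad\text{for all }s>0 .
\end{equation}
We say that a point is \emph{near} a set if their $k$-distance is $\lesssim1$.

\begin{lemma}[Ancona \cite{An87}]\label{lem:ancona}
Let $D$ be hyperbolic and satisfy \ref{D1}. If $w$ is near $\Gamma(x,y)$, then $g(x,y)\lesssim g(x,w)g(w,y)$.
\end{lemma}

\subsection{Deterministic comparison along geodesics}

Summing Lemma \ref{lem:comm} over Whitney balls gives the basic inequality.

\begin{lemma}\label{lem:master}
Assume \ref{D1}. Let $F\in C_c^\infty(D)$, $v=GF$, $\bar v=\bar GF$, and
$V(z)=\max_{0\le l\le3}\delta(z)^{\frac d2-1+l}\sup_{B_{\delta(z)/4}(z)}|\nabla^l\bar v|$. Then, for every $y\in D$,
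\begin{equation}\label{eq:master}
\int f_y|v-\bar v|\lesssim\Theta(y)V(y)+\int\theta\,V\,g(\cdot,y)\dd\mu .
\end{equation}
In particular,
\begin{equation}\label{eq:master2}
|g(x,y)-\bar g(x,y)|\lesssim\Theta(y)\bar g(x,y)+\int\theta(z)\,\bar g(x,z)\,g(z,y)\dd\mu(z).
\end{equation}
\end{lemma}

A \emph{chain} from $y$ to $x$ is a sequence $w_0=y,\dots,w_n=x$ of successive points of $\Gamma(y,x)$ at $k$-distance $1$ from one to the next; the last step may be shorter. We attach to each point the error
\[
\cE(w)=\Theta(w)+\int\theta\,g(w,\cdot)\,\bar g(w,\cdot)\dd\mu .
\]
By Lemma \ref{lem:basic}(iv), $\cE\lesssim1$. The next result is the core of the paper. It holds for each realization of $a$.

\begin{proposition}\label{prop:det}
Let $D$ be hyperbolic and satisfy \ref{D1}. For any chain from $y$ to $x$,
\[
\Big|\ln\frac{g(x,y)}{\bar g(x,y)}\Big|\lesssim\sum_{j=0}^n\cE(w_j).
\]
\end{proposition}

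\subsection{From averages to point values}

The last two ingredients are interior statements. They use neither \ref{D2} nor \ref{D3}, and they hold for any choice of $\kappa\in(0,1]$ in \eqref{eq:R}.

\begin{lemma}\label{lem:int}
We have $\|[E_i]_{B_1(x)}\|_p\lesssim1$. For $x\in\R^d$ and $R>0$ there is a random variable $\cI(x,R)$ with $\|\cI(x,R)\|_p\lesssim\cR(R)$ such that every $a$-harmonic function $u$ in $B=B_R(x)$ satisfies
\[
|u(x)-u^{R/2}(x)|\le\cI(x,R)[u]_B\qquad\text{and, if $R\ge2$,}\qquad R\,[\nabla u-\partial_iu^{R/2}(x)E_i]_{B_1(x)}\le\cI(x,R)[u]_B .
\]
\end{lemma}

\begin{lemma}\label{lem:point}
Assume \ref{D1} and $m\ge1$. There is a random variable $Y\in[0,1]$ with $\|Y\|_p\lesssim\cR(m)$ such that
\[
\Big|\ln\frac{G(x,y)}{\bar G(x,y)}\Big|\lesssim\Big|\ln\frac{g(x,y)}{\bar g(x,y)}\Big|+Y .
\]
\end{lemma}

\section{Potential theory and geometry: Arguments for Lemmas \ref{lem:basic} and \ref{lem:kappa}}\label{sec:pot}

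By \ref{D1}, the completion $\dot H^1_0(D)$ of $C_c^\infty(D)$ for the Dirichlet norm embeds in $L^2(\delta^{-2})$. It is stable under multiplication by bounded, locally Lipschitz functions $\zeta$ with $\delta|\nabla\zeta|$ bounded. Test the equation of $u=Gf$ with $\zeta^2u$ and apply \ref{D1} to $\zeta u$. This gives
\begin{equation}\label{eq:energy}
\frac\lambda H\int\frac{\zeta^2u^2}{\delta^2}\le\int\nabla(\zeta u)\cdot a\nabla(\zeta u)\le\int\zeta^2fu+\frac1\lambda\int|\nabla\zeta|^2u^2 .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:basic}]
Since $\int\delta^2f_y^2\approx1$, \eqref{eq:energy} with $\zeta=1$ gives $g(y,y)\lesssim1$. Let $G_B$ be the Green function of $B=B_{\delta(y)}(y)$. The difference $G-G_B$ is nonnegative and $a$-harmonic in each variable. By Harnack's inequality it is $\lesssim\delta(y)^{2-d}g(y,y)$ on $B_{\delta(y)/4}(y)^2$. So (i) follows from the classical two-sided bounds on $G_B$ \cite{LSW}.

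By (i), $u_y\approx\delta(y)^{1-d/2}$ on $B_{\delta(y)/4}(y)$. Outside $\supp f_y$, the function $u_y$ is positive and $a$-harmonic. Harnack's inequality now gives (ii). It also gives (iii) when $20|x-y|\ge\max\{\delta(x),\delta(y)\}$, because $B_{\delta(x)/50}(x)$ and $B_{\delta(y)/50}(y)$ are then disjoint. In the other case (iii) follows from (i) and (ii).

For (iv) we follow Agmon \cite{Ag} and take $\zeta=\exp(\alpha_0\min\{k(y,\cdot),N\})$ in \eqref{eq:energy}. Since $|\nabla\zeta|\le\alpha_0\zeta/\delta$, the last term is absorbed. Since $\zeta\lesssim1$ on $\supp f_y$, we obtain $\int\zeta^2u_y^2\delta^{-2}\lesssim1$. We then let $N\to\infty$.

Finally, by (ii), $g(w,y)u_w\le Cu_y$ on $\supp f_w$. The maximum principle extends this inequality to $D$, which proves (v).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:kappa}]
If $\delta(z)<t\delta(w)$, then $k(w,z)\ge\ln(1/t)$ and $|w-z|\ge\delta(w)/2$. So Lemma \ref{lem:basic}(iii)--(iv) gives \ref{D3} with $\kappa=\min\{1,2\alpha_0\}$.

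Let $D$ be Lipschitz, and let $P$ be the Poisson kernel of $-\Delta$ with pole $w$. By Dahlberg's theorem \cite{Da}, the nontangential maximal function of a harmonic extension is bounded in $L^2(\partial D)$ by its boundary values. This maximal function dominates the value at $w$ on a surface ball of radius $\approx\delta(w)$. By duality, $\int_{\partial D}P^2\lesssim\delta(w)^{1-d}$.

Let $\Delta_z=\partial D\cap B_{2\delta(z)}(z)$. On $\partial B_{\delta(z)/2}(z)$, the harmonic measure of $\Delta_z$ is $\gtrsim1$ and $\bar G(\cdot,z)\lesssim\delta(z)^{2-d}$. For $\delta(z)<\delta(w)/2$, the maximum principle thus yields
\[
\frac{\bar G(w,z)}{\delta(z)}\lesssim\delta(z)^{1-d}\int_{\Delta_z}P\lesssim\inf_{\Delta_z}MP,
\]
where $M$ is the Hardy--Littlewood maximal operator on $\partial D$. With $s=t\delta(w)$, Fubini's theorem gives
\[
\int_{\{\delta<s\}}\frac{\bar G(w,\cdot)^2}{\delta^2}\lesssim\int_{\partial D}MP(\xi)^2\int_{B_{2s}(\xi)}|z-\xi|^{1-d}\dd z\dd\xi\lesssim s\,\delta(w)^{1-d}.\qedhere
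\]
\end{proof}

We also need the following facts on geodesics.

\begin{lemma}\label{lem:geo}
\begin{enumerate}[label=(\alph*)]
\item Let $D$ be hyperbolic. For any chain from $y$ to $x$ and any $z\in D$, some $w_j$ is near both $\Gamma(y,z)$ and $\Gamma(x,z)$.
\item Under \ref{D2}, any chain satisfies $\delta(w_j)\gtrsim\min\{\delta(x),\delta(y)\}\,e^{c\min\{j,n-j\}}$.
\item Under \ref{D2}, if $d_D(x,w)\lesssim\delta(w)\lesssim d_D(x,z)+\delta(z)$, then $w$ is near $\Gamma(x,z)$.
\item Assume \ref{D2} and $\delta(o)\gtrsim\diam D$. On a chain from $o$ to $x$ we have $\delta(w_j)\gtrsim\delta(x)+d_D(x,w_j)$, and each interval $[r,2r]$ contains $\delta(w_j)$ for boundedly many $j$. The point $w_j$ in (a) satisfies $d_D(x,z)+\delta(z)\lesssim\delta(w_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The closed $h_0$-neighborhoods of $\Gamma(y,z)$ and $\Gamma(x,z)$ cover the connected set $\Gamma(y,x)$, so they meet on it.

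(b) Let $w$ be the point at Euclidean arclength $s$ from $x$, on the half of $\Gamma(x,y)$ next to $x$. Then $\max\{s/A',\delta(x)-s\}\le\delta(w)\le\delta(x)+s$. Hence
\begin{equation}\label{eq:cigar}
\delta(w)\approx\delta(x)+s,\qquad k(x,w)\approx\ln(1+s/\delta(x)).
\end{equation}
The same holds on the other half, which proves (b). It also shows that $k(x,y)\lesssim1$ if $d_D(x,y)\lesssim\min\{\delta(x),\delta(y)\}$.

(c) Fix a small $c>0$. If $\Gamma(x,z)$ has length at least $c\delta(w)$, let $w'$ be its point at arclength $c\delta(w)/2$ from $x$. Otherwise let $w'=z$. In both cases $d_D(w,w')\lesssim\delta(w)\lesssim\delta(w')$, so $k(w,w')\lesssim1$.

(d) All geodesics have length $\lesssim\diam D$, and $\delta\gtrsim\diam D$ on the half of $\Gamma(x,o)$ next to $o$. So \eqref{eq:cigar} holds on all of $\Gamma(x,o)$, which gives the first two claims. For the last one, apply \eqref{eq:cigar} also to a point of $\Gamma(z,o)$ near $w_j$.
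\end{proof}

\section{Deterministic comparison: Arguments for Lemma \ref{lem:master} and Proposition \ref{prop:det}}

\begin{proof}[Proof of Lemma \ref{lem:master}]
Let $f=f_y\operatorname{sgn}(v-\bar v)$ and $u=Gf$, so that $|u|\le u_y$. Take a Whitney partition of unity: $\sum_n\chi_n=1$ in $D$, with $\chi_n\in C_c^\infty(B^n)$ and $|\nabla^l\chi_n|\lesssim_l\delta^{-l}$, where the balls $B^n=B_{\delta(z_n)/100}(z_n)$ have bounded overlap. Then
\begin{equation}\label{eq:sum}
\int f_y|v-\bar v|=\int Fu-\int f\bar v=\int\nabla\bar v\cdot(\Id-a)\nabla u=\sum_n\int\nabla(\chi_n\bar v)\cdot(\Id-a)\nabla u .
\end{equation}
The sum converges absolutely, since $\sum_n|\nabla(\chi_n\bar v)|\lesssim|\nabla\bar v|+|\bar v|/\delta\in L^2(D)$.

Let $z\in B^n$. Caccioppoli's inequality and Lemma \ref{lem:basic}(ii) give
\[
[\nabla u]_{B^n}+\delta(z)[f]_{B^n}\lesssim\delta(z)^{-d/2}g(z,y).
\]
Moreover $|\nabla^l(\chi_n\bar v)|\lesssim\delta(z)^{1-l-d/2}V(z)$ for $l\le3$. If $B^n$ does not meet $\supp f_y$, Lemma \ref{lem:comm} therefore bounds the $n$-th term of \eqref{eq:sum} by $C\theta(z)V(z)g(z,y)$. We average this bound over $z\in B^n$, noting that $\mu(B^n)\approx1$. The remaining balls are bounded in number and lie in $B_{\delta(y)/4}(y)$. Each contributes at most $C\Theta(y)V(y)$. This proves \eqref{eq:master}.

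For $F=f_x$, interior estimates for the Laplacian and Lemma \ref{lem:basic}(ii) give $V\lesssim\bar g(x,\cdot)$. This yields \eqref{eq:master2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:det}]
Put $q_j=g(w_j,y)/\bar g(w_j,y)$ and $q_{-1}=1$. By Lemma \ref{lem:basic}(ii), $q_j\approx q_{j-1}$ for $0\le j\le n$. Fix $i\le n$. By Lemma \ref{lem:geo}(a), for each $z\in D$ there is $j\le i$ such that $w_j$ is near both $\Gamma(y,z)$ and $\Gamma(w_i,z)$.

\paragraph{Step 1: Upper bound.} For this $j$, Lemmas \ref{lem:ancona} and \ref{lem:basic}(v) give
\[
\bar g(w_i,z)\,g(z,y)\lesssim\bar g(w_i,w_j)\,\bar g(w_j,z)\,g(z,w_j)\,g(w_j,y)\lesssim\bar g(w_i,y)\,q_j\,\bar g(w_j,z)\,g(w_j,z).
\]
We insert this in \eqref{eq:master2} for the pair $(w_i,y)$ and divide by $\bar g(w_i,y)$. Using $q_j\lesssim q_{j-1}$, we obtain
\[
q_i\le1+C\sum_{j=0}^i\cE(w_j)\,q_{j-1}.
\]
By induction, $q_i\le\prod_{j\le i}(1+C\cE(w_j))$.

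\paragraph{Step 2: Lower bound.} In the same way,
\[
\bar g(y,z)\,g(z,w_i)\lesssim\bar g(y,w_j)\,\bar g(w_j,z)\,g(z,w_j)\,g(w_j,w_i)\lesssim g(y,w_i)\,q_j^{-1}\,\bar g(w_j,z)\,g(w_j,z).
\]
We insert this in \eqref{eq:master2} for the pair $(y,w_i)$ and divide by $g(y,w_i)$. The local term becomes $\Theta(w_i)q_i^{-1}$. Hence $q_i^{-1}\le1+C\sum_{j\le i}\cE(w_j)q_{j-1}^{-1}$, and $q_i^{-1}\le\prod_{j\le i}(1+C\cE(w_j))$. We conclude by taking $i=n$.
\end{proof}

\section{Interior estimates: Arguments for Lemmas \ref{lem:int} and \ref{lem:point}}\label{sec:int}

\begin{proof}[Proof of Lemma \ref{lem:int}]
We take $x=0$ and write $[u]_r=[u]_{B_r}$, $\Theta_r=\Theta(0,r)$ and $\theta_r=\theta(0,r)$. Apply Lemma \ref{lem:comm} to the function $\zeta$ of \eqref{eq:newton} and to its derivatives. If $v$ is $a$-harmonic in $B_r$, we get
\begin{equation}\label{eq:incr}
|\nabla^n(v^{tr}-v^r)(0)|\lesssim_t\theta_r\,r^{1-n}[\nabla v]_r,\qquad n=0,1,2 .
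\end{equation}
Let $r_*\ge1$ be the smallest power of $2$ with $\sum_{2^j\ge r_*}\Theta_{2^j}\le c_0$, where $c_0$ is a small constant fixed below. By \ref{A3} and Markov's inequality, the probability of $r_*>2^l$ is $\lesssim2^{-lp\nu/2}$ for every $p$. So all moments of $r_*$ are bounded. By Caccioppoli's inequality, $[E_i]_r\lesssim1$ for $r\ge r_*$. Thus $[E_i]_1\lesssim r_*^{d/2}$, which is the first claim.

\paragraph{Step 1: Large-scale $C^{0,1}$ and $C^{1,1}$ estimates.} These are known \cite{AKM,FO,GNO}; we give a proof under our assumptions. Let $\mathcal A_1$ be the space of constants, and $\mathcal A_2$ the space of functions $c+\xi\cdot(z+\phi(z))$. For $n\in\{1,2\}$ let $\ell_r\in\mathcal A_n$ minimize $[u-\ell]_r$, and put $X(r)=r^{-n}[u-\ell_r]_r$. We claim that
\begin{equation}\label{eq:reg}
X(r)\lesssim X(R)\qquad\text{for }r_*\le r\le R .
\end{equation}
Fix $t\le\frac14$ and $s\in(0,1)$. For $r_*\le r\le R$ let $v=u-\ell_r$, and write $M(r)=\nabla^n(u-\ell_r)^{r/4}(0)$ for any radius $r\le R$. If $c_0$ is small in terms of $s$, there is a harmonic function $h$ with $[v-h]_{r/2}\le s[v]_r$. Indeed, by Caccioppoli and Rellich, a rescaled and normalized sequence of counterexamples would have a limit point in $L^2(B_{1/2})$, and this limit is harmonic by Lemma \ref{lem:comm}.

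The mean value property gives $|\nabla^nh(0)-M(r)|\lesssim sX(r)$. We compare $v$ on $B_{tr}$ with the Taylor polynomial of $h$ of degree $n-1$. If $n=2$, we add $\nabla h(0)\cdot(\phi-\fint_{B_r}\phi)$ to it, so that it belongs to $\mathcal A_2$. This gives
\begin{equation}\label{eq:one}
X(tr)\le C|M(r)|+C\big(t+t^{-n-\frac d2}(s+c_0)\big)X(r)\le C|M(r)|+\tfrac12X(r),
\end{equation}
once $t$, then $s$, then $c_0$ are small. Next,
\begin{equation}\label{eq:two}
|M(tr)-M(r)|\le|\nabla^n(v^{tr/4}-v^{r/4})(0)|+|\nabla^n(\ell_r-\ell_{tr})^{tr/4}(0)|\lesssim_t\Theta_rX(r).
\end{equation}
The first term is bounded by \eqref{eq:incr} and Caccioppoli's inequality. The second vanishes if $n=1$. If $n=2$, let $\xi$ be the slope of $\ell_r-\ell_{tr}$. As $c_0$ is small, $r|\xi|\lesssim_t[\ell_r-\ell_{tr}]_{tr}\lesssim_tr^2X(r)$. The second term is then at most $|\xi|\,|\nabla^2\phi^{tr/4}(0)|\lesssim_t|\xi|\Theta_r/r$, which proves \eqref{eq:two}.

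Let $X^*$ be the maximum of $X$ over the radii $t^jR\ge r_*$. By \eqref{eq:two}, $|M|\le CX(R)+C_tc_0X^*$ at these radii. For $c_0$ small, \eqref{eq:one} then gives $X^*\lesssim X(R)$, and \eqref{eq:reg} follows.

\paragraph{Step 2: Conclusion.} For $R<2$ take $\cI=C$ and use local boundedness. For $R\ge2$ put
\[
T=r_*+R\Theta_R+\sum_{r=2^{-j}R\ge1,\ j\ge0}r\theta_r,\qquad\cI=Cr_*^{d/2}\,T/R .
\]
By \eqref{eq:Rprop} and $\kappa\le1$, we have $\|\cI\|_p\lesssim\cR(R)$. If $R<4r_*$, both claims follow from local boundedness and Caccioppoli's inequality. Otherwise normalize $[u]_R=1$, let $r_0=2^{-J}R\in[r_*,2r_*)$, and let $r$ run over the radii $2^{-j}R\in[r_0,R/2]$.

By \eqref{eq:reg} with $n=1$, we have $[\nabla u]_r\lesssim1/R$ and $|u(0)-u^{r_0}(0)|\lesssim r_0/R$. Summing \eqref{eq:incr} gives $|u(0)-u^{R/2}(0)|\lesssim T/R$.

Now take $n=2$, and let $\xi_r$ be the slope of $\ell_r$. By \eqref{eq:reg}, $|\xi_{2r}-\xi_r|\lesssim r/R^2$, and $|\xi_R|\lesssim1/R$. Thus $\xi=\xi_{r_0}$ and $v=u-\xi\cdot(z+\phi)$ satisfy $|\xi|\lesssim1/R$ and $[\nabla v]_r\lesssim r/R^2$. Summing \eqref{eq:incr} gives $|\nabla v^{R/2}(0)|\lesssim T/R^2$. Since $|\nabla\phi^{R/2}(0)|\lesssim\Theta_R$, it follows that $|\nabla u^{R/2}(0)-\xi|\lesssim T/R^2$. Hence $[\nabla u-\partial_iu^{R/2}(0)E_i]_{r_0}\lesssim T/R^2$. Restricting to $B_1$ costs a factor $r_0^{d/2}$.
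\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:point}]
Let $r_j=2^{-j}\delta(x)/100$, $s_j=2^{-j}\delta(y)/100$ and $G_j=\int\varrho_{x,r_j}G\varrho_{y,s_j}$, and define $\bar G_j$ likewise. Note that $G_0/\bar G_0=g(x,y)/\bar g(x,y)$. Let $J\ge0$ be minimal with $5\max\{r_J,s_J\}\le|x-y|$. Then $r_J,s_J\gtrsim m$, and $\bar G_J=\bar G(x,y)$ by the mean value property. Lemma \ref{lem:int} and Harnack's inequality, applied in each variable, give
\begin{equation}\label{eq:GJ}
G_J\approx G(x,y),\qquad|G(x,y)-G_J|\lesssim\big(\cI(x,2r_J)+\cI(y,2s_J)\big)G(x,y).
\end{equation}
This settles the case $J=0$.

If $J\ge1$, all the balls involved lie in $B_{\delta(y)/4}(y)$, and $r_j\approx s_j\gtrsim|x-y|$ for $j\le J$. By Lemma \ref{lem:basic}, $G(x,y)\approx\bar G(x,y)\gtrsim\bar G_0\approx G_0$. We pass from $j$ to $j+1$ by halving one radius at a time. Let $u=G\varrho_{y,s}$, and let $\zeta$ be given by \eqref{eq:newton} at $x$ with $t=\frac12$. Halving $r$ changes $\int\varrho_{x,r}(G-\bar G)\varrho_{y,s}$ by
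\[
\int\nabla\zeta\cdot\nabla u-\int\zeta\varrho_{y,s}=\int\nabla\zeta\cdot(\Id-a)\nabla u .
\]
By Lemma \ref{lem:comm}, the modulus of this is $\lesssim\Theta(x,r)\big(r^{1-d/2}(\int|\nabla u|^2)^{1/2}+r^{2-d}\big)$. By Lemma \ref{lem:basic}(i), both $\int|\nabla u|^2\lesssim\int\varrho_{y,s}u$ and $r^{2-d}$ are $\lesssim\bar G(x,y)$. Therefore
\[
|G_J-\bar G_J|\lesssim|G_0-\bar G_0|+\bar G(x,y)\sum_{j<J}\big(\Theta(x,r_j)+\Theta(y,s_j)\big).
\]
By \ref{A3} and \eqref{eq:Rprop}, the sum has $\|\cdot\|_p\lesssim\cR(m)$. We combine this with \eqref{eq:GJ}, and use that $|\ln q|\approx|q-1|$ for $q\approx1$.
\end{proof}

\section{Annealed estimates: Proofs of Theorems \ref{th:hyp} and \ref{th:main} and of Corollary \ref{cor}}\label{sec:ann}

We use H\"older's and Minkowski's inequalities in probability without comment.

\begin{proof}[Proof of Theorem \ref{th:hyp}]
Let $\alpha=\min\{\alpha_0,\nu/2\}$. By \ref{A3} and $\Theta\le1$, we have $\|\Theta(z)\|_p\lesssim\delta(z)^{-\alpha}\le\delta(w)^{-\alpha}e^{\alpha k(w,z)}$. The Cauchy--Schwarz inequality and Lemma \ref{lem:basic}(iv) give
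\begin{equation}\label{eq:crude}
\|\cE(w)\|_p\lesssim\|\Theta(w)\|_p+\Big(\int\|\Theta\|_p^2\,\bar g(w,\cdot)^2\dd\mu\Big)^{1/2}\lesssim\delta(w)^{-\alpha}.
\end{equation}
Also $\cE\lesssim1$. The theorem follows from Proposition \ref{prop:det} and from Lemma \ref{lem:point} with $\kappa=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We first prove that $g$ and $\bar g$ are comparable, and then use this to improve \eqref{eq:crude}.

\paragraph{Step 1: Comparability.} Let $\delta(x),\delta(y)\gtrsim1$. Take a chain from $y$ to $x$ and put $j^*=\min\{j,n-j\}$. By \eqref{eq:crude} and Lemma \ref{lem:geo}(b), $\|\cE(w_j)\|_p\lesssim e^{-2cj^*}$ for all $p$, with $c>0$ independent of $p$. Let $J$ be the largest value of $j^*$ for which $\cE(w_j)>e^{-cj^*}$, and $J=0$ if there is none. By Markov's inequality, the probability of $J\ge l$ is $\lesssim e^{-cpl}$ for every $p$. Since $\cE\lesssim1$, we have $\sum_j\cE(w_j)\lesssim1+J$. So this sum has bounded exponential moments of all orders, and Proposition \ref{prop:det} yields
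\begin{equation}\label{eq:comp}
\|g(x,y)/\bar g(x,y)\|_p+\|\bar g(x,y)/g(x,y)\|_p\lesssim1\qquad\text{if }\delta(x),\delta(y)\gtrsim1 .
\end{equation}

\paragraph{Step 2: The sharp bound on $\cE$.} We claim that
\begin{equation}\label{eq:sharp}
\|\cE(w)\|_p\lesssim\cR(\delta(w)).
\end{equation}
We may assume $r=\delta(w)\ge4$. The term $\Theta(w)$ is covered by \eqref{eq:Rprop}. On $\{\delta\ge1\}$ we use \eqref{eq:comp}, then \eqref{eq:layer} on dyadic layers and Lemma \ref{lem:basic}(iv) on $\{\delta\ge r\}$:
\[
\Big\|\int_{\{\delta\ge1\}}\theta\,g(w,\cdot)\bar g(w,\cdot)\dd\mu\Big\|_p\lesssim\int_{\{\delta\ge1\}}\eta(\delta)\,\bar g(w,\cdot)^2\dd\mu\lesssim\eta(r)+\sum_{1\le2^j\le r}\eta(2^j)\Big(\frac{2^j}r\Big)^\kappa\lesssim\cR(r).
\]
On $\{\delta<1\}$, \eqref{eq:comp} is not available. We use \eqref{eq:energy} for $u_w$ with $\zeta=\min\{1,(2-\delta)_+\}$, which vanishes on $\supp f_w$. It gives
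\[
\int_{\{\delta<1\}}g(w,\cdot)^2\dd\mu\lesssim\int_{\{1\le\delta\le2\}}g(w,\cdot)^2\dd\mu .
\]
By \eqref{eq:comp} and \eqref{eq:layer}, the right-hand side has $\|\cdot\|_p\lesssim r^{-\kappa}$. As $\theta g\bar g\le g^2+\bar g^2$, the claim follows.

\paragraph{Step 3: Proof of \eqref{eq:main}.} By \eqref{eq:sharp}, Lemma \ref{lem:geo}(b) and \eqref{eq:Rprop}, we have $\sum_j\|\cE(w_j)\|_p\lesssim\cR(m)$. Proposition \ref{prop:det} and Lemma \ref{lem:point} then give $\|\ln(G/\bar G)\|_p\lesssim\cR(m)$. Lemma \ref{lem:point} and \eqref{eq:comp} give the first part of \eqref{eq:main}. The second follows from $|q-1|\le\max\{1,q\}|\ln q|$.

\paragraph{Step 4: Derivatives.} Let $R_x=m_x/4\ge2$ and $B^x=B_{R_x}(x)$, and likewise for $y$. On $B^x\times B^y$, both Green functions are comparable to their values at $(x,y)$. By \eqref{eq:main}, $\|G-\bar G\|_p\lesssim\cR(m)\bar G(x,y)$ there. Consider the operators
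\[
T_xu=R_x\nabla u|_{B_1(x)},\qquad S_xu=R_x\,\partial_iu^{R_x/2}(x)\,E_i|_{B_1(x)}
\]
between $L^2$ spaces with averaged norms. By Lemma \ref{lem:int}, the norm of $S_x$ has bounded moments, and $T_x-S_x$ has norm at most $\cI(x,R_x)$ on $a$-harmonic functions. For harmonic $u$ we have $\partial_iu^{R_x/2}(x)=\partial_iu(x)$. So \eqref{eq:grad} follows from $T_xG-S_x\bar G=(T_x-S_x)G+S_x(G-\bar G)$. As $G$ is $a$-harmonic in each variable, \eqref{eq:mixed} follows in the same way from
\[
T_xT_yG-S_xS_y\bar G=(T_x-S_x)T_yG+S_x(T_y-S_y)G+S_xS_y(G-\bar G).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Let $\zeta$ be a Lipschitz cut-off equal to $1$ near a point $x'$. If $u$ is $a$-harmonic near $D\cap\supp\zeta$ and $\zeta u\in\dot H^1_0(D)$, then
\begin{equation}\label{eq:rep}
u(x')=\int a\nabla\zeta\cdot\big(u\,\nabla G(x',\cdot)-G(x',\cdot)\nabla u\big).
\end{equation}
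Take $x'\in B_{\delta(x)/2}(x)$, and $\zeta$ equal to $1$ on $B_{2R}(x)$ and $0$ outside $B_{3R}(x)$. Put $U=D\cap B_{4R}(x)\setminus B_R(x)$. Caccioppoli's inequality gives $u(x')^2\lesssim R^{-4}\int_Uu^2\int_UG(x',\cdot)^2$. For $z\in U$, the point $w$ is near $\Gamma(x',z)$ by Lemma \ref{lem:geo}(c). So Lemmas \ref{lem:basic} and \ref{lem:ancona} give $G(x',z)\lesssim u_w(x)u_w(z)$ and $\int_Uu_w^2\lesssim R^2$. Hence
\[
|u(x')|\lesssim R^{\frac d2-1}u_w(x)\Big(R^{-d}\int_Uu^2\Big)^{1/2},\qquad R^{\frac d2-1}u_w(x)\lesssim\frac{g(x,w)}{\bar g(x,w)}R^{d-2}\bar G(x,w).
\]
We conclude by \eqref{eq:comp} and by Lemma \ref{lem:int} in $B_{\delta(x)/2}(x)$.

(ii) Let $\xi_r\in D\cap B_r(\xi)$ satisfy $\delta(\xi_r)\approx r$. For every operator satisfying \ref{A1} in an NTA domain, $\omega^y(B_r(\xi))\approx r^{d-2}G(y,\xi_r)$; see \cite{CFMS} and \cite[Ch.~1]{Ke}. Now apply \eqref{eq:main}.

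(iii) In an unbounded inner uniform domain, an operator satisfying \ref{A1} has, up to a factor, exactly one positive solution that vanishes on $\partial D$ in the local $H^1_0$ sense \cite[Ch.~4]{GSC}. Fix $o$ with $\delta(o)\ge1$ and points $y_n$ with $\delta(y_n)\to\infty$. Put $K_n=G(\cdot,y_n)/G(o,y_n)$. On any $d_D$-bounded set, Lemmas \ref{lem:geo}(c) and \ref{lem:ancona} give $K_n\lesssim u_w/u_w(o)$ for a suitable fixed $w$ and all large $n$. By Caccioppoli's inequality, every limit point of $K_n$ vanishes on $\partial D$. So $K_n$ converges to the positive solution $K$ with $K(o)=1$, and likewise $\bar K_n\to\bar\tau/\bar\tau(o)$.

By \eqref{eq:main}, a subsequence of $Z_n=G(o,y_n)/\bar G(o,y_n)$ converges to some $Z$, weakly in every $L^p$ of the probability space. By convexity $\langle1/Z\rangle<\infty$, so $Z>0$. Set $\tau=Z\bar\tau(o)K$. The factor $K_n(x)/\bar K_n(x)$ is bounded by a deterministic constant and converges almost surely. Hence $G(x,y_n)/\bar G(x,y_n)=Z_nK_n(x)/\bar K_n(x)$ converges weakly to $\tau(x)/\bar\tau(x)$, and \eqref{eq:main} passes to the limit.
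\end{proof}

\section{Expansion up to the boundary: Proof of Theorem \ref{th:bdry}}\label{sec:bdry}

\begin{proof}
Let $L=1/\eps$ and $D=L\Omega$. We replace $u_\eps$ by $u=L^{1-d/2}u_\eps(\cdot/L)$, rescale $\bar u$, $\tau_\eps$ and $\bar\tau$ in the same way, and view $\gamma$ and $\cS$ as functions on $D$. Fix $o\in L\supp f_0$. By Lemma \ref{lem:basic} and the maximum principle, $\tau\approx u_o$ and $\bar\tau\approx\bar u_o$. The right-hand sides vanish where $\delta<\delta_0L$, and $\delta_0L\ge8$. Given $x$, set
\[
v=u-\gamma(x)\tau,\qquad\bar v=\bar u-\gamma(x)\bar\tau=(\gamma-\gamma(x))\bar\tau .
\]
We must bound $v(x)/\tau(x)$.

\paragraph{Step 1: The case $\delta(x)\ge\frac14$.} The function $V$ of Lemma \ref{lem:master} satisfies
\[
V(z)\lesssim\Big(\frac{d_D(x,z)+\delta(z)}L\Big)^\beta\bar g(o,z).
\]
For $\delta(z)\le\delta_0L/2$ this follows from the H\"older bound on $\gamma$, since $\bar v$ is harmonic in $B_{\delta(z)}(z)$. For the other $z$, we have $V\lesssim1$ by scaling and the right-hand side is $\gtrsim1$.

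Take a chain from $o$ to $x$. For each $z$, Lemmas \ref{lem:geo}(a),(d), \ref{lem:ancona} and \ref{lem:basic}(v) provide $j$ with
\[
V(z)g(z,x)\lesssim\Big(\frac{\delta(w_j)}L\Big)^\beta\,\frac{\bar g(o,w_j)}{g(o,w_j)}\,g(o,x)\,\bar g(w_j,z)g(w_j,z).
\]
So \eqref{eq:master} gives
\[
\int f_x|v-\bar v|\lesssim g(o,x)Z,\qquad Z=\sum_j\Big(\frac{\delta(w_j)}L\Big)^\beta\frac{\bar g(o,w_j)}{g(o,w_j)}\,\cE(w_j).
\]
By \eqref{eq:comp}, \eqref{eq:sharp} and Lemma \ref{lem:geo}(d), $\|Z\|_p\lesssim\cS(x)$.

Let $R=\delta(x)/400$ and $\cI=\cI(x,R)$. We have $\bar v^{R/2}(x)=\bar v(x)=0$, and $[v]_{B_R(x)}\lesssim\fint_{B_{2R}(x)}|v|$ by local boundedness. Lemma \ref{lem:int} thus gives
\[
|v(x)|\lesssim(1+\cI)\fint_{B_{2R}(x)}|v-\bar v|+\cI\sup_{B_{2R}(x)}|\bar v|\lesssim\tau(x)\Big((1+\cI)Z+\cI\Big(\frac{\delta(x)}L\Big)^\beta\frac{\bar g(o,x)}{g(o,x)}\Big).
\]
Taking moments proves \eqref{eq:bdry} in this case.

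\paragraph{Step 2: The case $\delta(x)<\frac14$.} Let $\Lambda=\{\frac12<\delta<3\}$. We use \eqref{eq:rep} for $v$ with $\zeta=\min\{1,(2-\delta)_+\}$. Interior estimates on small balls covering $\{1\le\delta\le2\}$ give $|v(x)|\lesssim\int_\Lambda G(x,\cdot)|v|$. Let $w\in\Gamma(x,o)$ satisfy $\delta(w)=\frac12$. Then $d_D(x,w)\lesssim1$ by \eqref{eq:cigar}. By Lemma \ref{lem:geo}(c), $w$ is near $\Gamma(x,z)$ for all $z\in\Lambda$. Lemmas \ref{lem:basic} and \ref{lem:ancona} yield
\[
\frac{|v(x)|}{\tau(x)}\lesssim\int_\Lambda\frac{g(x,z)g(z,o)}{g(x,o)}\frac{|v(z)|}{\tau(z)}\dd z\lesssim\int_\Lambda\frac{g(w,z)g(z,o)}{g(w,o)}\frac{|v(z)|}{\tau(z)}\dd z .
\]
The points $w,z,o$ all have $\delta\ge\frac12$. When we take moments, \eqref{eq:comp} thus allows us to replace $g$ by $\bar g$. Take a chain from $o$ to $w$, and for $z\in\Lambda$ let $w_j$ be given by Lemma \ref{lem:geo}(a). Then $\bar g(w,z)\bar g(z,o)/\bar g(w,o)\lesssim\bar g(w_j,z)^2$. By Step 1 at the point $z$ and Lemma \ref{lem:geo}(d),
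\[
\Big\|\frac{v(z)}{\tau(z)}\Big\|_{2p}\le\Big\|\frac{u(z)}{\tau(z)}-\gamma(z)\Big\|_{2p}+|\gamma(z)-\gamma(x)|\lesssim\cS(x)+\Big(\frac{\delta(w_j)}L\Big)^\beta .
\]
With \eqref{eq:layer} and \eqref{eq:Rprop} we conclude that
\[
\Big\|\frac{v(x)}{\tau(x)}\Big\|_p\lesssim\sum_j\delta(w_j)^{-\kappa}\Big(\cS(x)+\Big(\frac{\delta(w_j)}L\Big)^\beta\Big)\lesssim\cS(x).
\]

\paragraph{Step 3: The gradient.} If $\delta(x)\le1$, then on $B_{\delta(x)/2}(x)$ we have $\tau\approx\tau(x)$ and $|\gamma-\gamma(x)|\lesssim L^{-\beta}\lesssim\cS(x)$. The last claim follows from \eqref{eq:bdry} and Caccioppoli's inequality for $v$.
\end{proof}

\section{The lower bound: Proof of Proposition \ref{prop:low}}\label{sec:low}

\begin{proof}
We have $D'=\Phi(D)=\R^d\setminus(S+[-\frac58,\frac58]^d)\supset D$. Let $G'$ be the Green function of $-\Delta$ in $D'$, and let $u'=G'f_x$. We extend $u'$ and $\bar u_x$ by zero. As noted in Section \ref{sec:ex}, $G(x,y)=G'(x,y)$. The difference $G'-\bar G$ is nonnegative and harmonic in each variable in $D$, and $\bar G(x,y)\approx\delta(x)^{2-d}$. By Harnack's inequality,
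\[
\frac{G(x,y)}{\bar G(x,y)}-1\approx\int f_x(u'-\bar u_x)=\int|\nabla(u'-\bar u_x)|^2\ge\int_{\R^d\setminus D}|\nabla u'|^2\gtrsim\int_{\R^d\setminus D}u'^2 .
\]
The last step is Poincar\'e's inequality in each cube $n+[-\frac34,\frac34]^d$, $n\in S$, since $u'$ vanishes on $n+[-\frac58,\frac58]^d$.

For $\xi\in\partial D$, the function $u'$ is positive and harmonic in $B_{1/8}(\xi)$, and $|B_{1/16}(\xi)\setminus D|\gtrsim1$. So Harnack's inequality gives $u'(z)^2\lesssim\int_{B_1(z)\setminus D}u'^2$ for $z\in D$ with $\delta(z)<\frac1{50}$. We integrate in $z$, use $u'\ge\bar u_x$, and apply \eqref{eq:energy} with $\zeta=\min\{1,(2-100\delta)_+\}$:
\[
\int_{\R^d\setminus D}u'^2\gtrsim\int_{\{\delta<1/50\}}\bar u_x^2\gtrsim\int_{\{\delta<1/100\}}\frac{\bar u_x^2}{\delta^2}.
\]
In this layer, $\bar u_x=\delta(x)^{d/2-1}\bar G(x,\cdot)$.
\end{proof}

\appendix
\section{Ancona's inequality: Proof of Lemma \ref{lem:ancona}}

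We include a proof to show that the constant depends only on $d$, $\lambda$, $H$ and $h_0$. The argument is adapted from Gou\"ezel and Lalley \cite{GL}.

\begin{proof}
By Lemma \ref{lem:basic}(ii) we may assume that $w$ lies on the geodesic. Parametrize it by $k$-length, with $w=\Gamma(0)$, $x=\Gamma(-s)$ and $y=\Gamma(t)$. For the same reason we may assume $s,t\ge32$. Let $U(s)$ be the closed $k$-ball of center $\Gamma(s)$ and radius $|s|/8$, and set
\[
M(s,t)=\sup\Big\{\frac{G(x',y')}{u_w(x')u_w(y')}:\ x'\in U(-s),\ y'\in U(t)\Big\}.
\]
By Lemma \ref{lem:basic}(ii)--(iii) it suffices to prove $M(s,t)\lesssim1$, and this holds if $s,t\le64$.

Let $s\ge\max\{t,64\}$, $x'\in U(-s)$ and $y'\in U(t)$. Let $G'$ be the Green function of $D'=D\setminus U(-s/2)$. On $U(-s/2)$ we have $G(\cdot,y')\le M(s/2,t)u_w(y')u_w$. The function $G(\cdot,y')-G'(\cdot,y')\in\dot H^1_0(D)$ is $a$-harmonic in $D'$, and $u_w$ is a supersolution. By the maximum principle,
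\[
G(x',y')\le M(s/2,t)\,u_w(x')u_w(y')+G'(x',y').
\]
Consider a curve of $k$-length $\ell$ from $x'$ to $y'$ in $D'$. Adding two geodesic arcs gives a curve from $\Gamma(-s)$ to $\Gamma(t)$, of length at most $\ell+s/4$, that still avoids $U(-s/2)$. In a hyperbolic space, each point of a geodesic is within $h_0\log_2\ell'+1$ of any curve of length $\ell'\ge1$ with the same endpoints \cite[Prop.~III.H.1.6]{BH}. Hence
\[
\ell\ge\ell_s:=2^{(s/16-1)/h_0}-s/4 .
\]
The proof of Lemma \ref{lem:basic}(iv) applies to $G'f_{y'}$, with $k(y',\cdot)$ replaced by the infimum of the $k$-lengths of curves in $D'$. The points $x',y'$ are at $k$-distance at least $1$ from $U(-s/2)$, so Harnack's inequality turns that estimate into
\[
G'(x',y')\lesssim(\delta(x')\delta(y'))^{1-d/2}e^{-\alpha_0\ell_s}.
\]
On the other hand, $u_w(x')u_w(y')\gtrsim(\delta(x')\delta(y'))^{1-d/2}e^{-Cs}$. Therefore
\[
M(s,t)\le M(s/2,t)+Ce^{Cs-\alpha_0\ell_s}\le M(s/2,t)+C'/s .
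\]
The symmetric inequality holds if $t\ge\max\{s,64\}$. We halve the larger argument repeatedly, until both lie in $[32,64]$. The errors form two geometric series, so $M(s,t)\lesssim1$.
\end{proof}

\end{document}
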